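\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\II}{\mathbb I_{m,q}}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\title{Global convergence of iterated bi-dual intersection operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\II$ be the indexed bi-dual intersection operator in $\R^n$, where $n\ge3$ and $2\le m\le n-1$. We prove that the volume-normalized iterates of every star body converge, uniformly and at a geometric rate, to the Euclidean ball if $q<n$ and to a centered ellipsoid if $q=n$. This holds for every integer $q\in(1,n]$, and for every real $q\in(1,n]$ when $m=2$ or $m=n-1$. Fixed and periodic points are classified as a consequence. In particular, the iterated intersection bodies of any star body converge to the ball in the Banach--Mazur distance. For $q=n$ the main step is a one-sided gradient inequality which prevents an orbit from splitting into several ellipsoids. Noninteger indices for $m=2$ are reached through a rearrangement inequality for planar strips. Noninteger $q>n/m$ with $3\le m\le n-2$ remain open.
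\end{abstract}

\section{Introduction}

A classification of the periodic shapes of an operator identifies the possible limits of its orbits, but it does not show that any orbit has a limit. Lin \cite{Lin} classified the periodic shapes of the bi-dual intersection operator $\mathbb I_{m,m+1}$ and proved convergence for bodies near the ball. Here we prove convergence for all star bodies, over a range of indices which includes the affine endpoint and hence the classical intersection body operator.

\subsection{The indexed operator and the main theorem}

A star body $K\subset\R^n$ is determined by a positive continuous radial function $\rho_K$ on $\Sph$. The operators of Cai, Leng, Wu and Xi \cite{CLWX1,CLWX2} are given, up to a dimensional constant, by
\[
 \rho_{\II K}(x)^{n-m}=\int_{\xi\ni x}|K\cap\xi|_m^{\,q-1}\,d\xi ,
\]
where $\xi$ runs over the $m$-dimensional subspaces through $x$, with the invariant probability. We call a real index $q\in(1,n]$ \emph{admissible} if at least one of the following holds:
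\[
 q\text{ is an integer};\qquad m\in\{2,n-1\};\qquad q\le n/m .
\]

\begin{theorem}[Global convergence]\label{thm:main}
Let $n\ge3$ and $2\le m\le n-1$, and let $q$ be admissible. Given a star body $K$, let $K_k$ be the dilate of $\II^{\,k}K$ with the volume of $B_2^n$. There are a centered ellipsoid $K_\infty$ and constants $C<\infty$, $\alpha<1$, depending on $K$, such that
\[
 \|\rho_{K_k}-\rho_{K_\infty}\|_\infty\le C\alpha^k\qquad(k\ge0).
\]
If $q<n$, then $K_\infty=B_2^n$.
\end{theorem}

\begin{corollary}[Fixed and periodic points]\label{cor:periodic}
Under the same assumptions, let $r\ge1$. Then $\II^{\,r}K$ is a dilate of $K$ if and only if $K$ is a centered ball (for $q<n$) or a centered ellipsoid (for $q=n$).
\end{corollary}

Let $I$ be the intersection body operator, $\rho_{IK}(u)=|K\cap u^\perp|_{n-1}$. Since $I^2K$ is a dilate of $\mathbb I_{n-1,n}K$, we may apply Theorem~\ref{thm:main} to $K$ and to $IK$.

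\begin{corollary}[Iterated intersection bodies]\label{cor:I}
For $n\ge3$ and every star body $K\subset\R^n$, the Banach--Mazur distance $d_{BM}(I^kK,B_2^n)$ tends to $1$ at a geometric rate.
\end{corollary}

For $q>n$ the ball does not even attract nearby bodies (Remark~\ref{rem:sharp}). The case $m=1$ is elementary: on symmetric bodies the operator acts, up to a constant, by $\rho\mapsto\rho^{(q-1)/(n-1)}$, so all normalized orbits tend to the ball when $1<q<n$.

We expect Theorem~\ref{thm:main} to hold for all real $q\in(1,n]$. This is \emph{not} proved here when $3\le m\le n-2$ and $q\in(n/m,n)$ is not an integer; there are no such cases for $n\le4$. For these indices our proof reduces convergence to the classification of smooth fixed points.

\subsection{Relation to earlier results}

Fish, Nazarov, Ryabogin and Zvavitch \cite{FNRZ} proved that $I^kK$ converges to the ball when $K$ is close to it. Corollary~\ref{cor:I} removes that hypothesis. Milman, Shabelman and Yehudayoff \cite{MSY} answered questions of Lutwak and Gardner by showing that $I^2K=cK$ only for centered ellipsoids. They introduced continuous Steiner symmetrization as the variation for such problems, and Lin and Xiong \cite{LX} extended their method to intersection bodies of lower order.

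The main theorem of \cite{Lin} is Corollary~\ref{cor:periodic} for $q=m+1<n$. The arXiv record of that paper also carries a title referring to general integer indices, so we claim no priority for Corollary~\ref{cor:periodic} when $q$ is an integer. The contributions here are global convergence and the noninteger indices. From \cite{Lin} we use the graph coordinates, the spectral data of the Radon transform, and a monotone norm ratio which goes back to Boyd \cite{Boyd}.

Under central projection, the case $q=n$ corresponds to the endpoint inequality for the $(m-1)$-plane transform on $\R^{n-1}$ \cite{Christ,Drouot}. For the Radon transform, Christ asked whether all nonnegative critical points are extremizers; see Galanos \cite{Galanos}. Theorem~\ref{thm:fixed} gives a positive answer for every $m$. For hyperplanes, the regularity of critical points is due to Christ and Xue \cite{CX}, and solutions bounded on the sphere were classified in \cite{MSY}.

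\subsection{The proof mechanism}

After a suitable dilation, an orbit is a bounded descent sequence for an energy $J$. For $q<n$ it is precompact, and convergence follows from the classification of fixed points. For $q=n$ compactness is lost to $SL(n)$, and the orbit could a priori approach a union of $L$ ellipsoids drifting apart. We exclude this without estimating their interaction. A suitable sum of $L$ ellipsoids has energy at most $L$ times that of the ball, and $J$ is uniformly convex transversally to the family of these sums. Together the two facts make the steps of the orbit summable. The decomposition is in the style of Struwe \cite{Struwe}, and the use of a one-sided gradient inequality near several bubbles follows Brendle's work on the Yamabe flow \cite{Brendle}.

For fixed points we use an infinitesimal form of the variation of \cite{MSY,Lin}. There the integrality of the exponent serves to expand a power into volumes of polytopes. For $m=2$ we replace this expansion by a count of crossing points. The resulting inequality is related to a rearrangement conjecture of Baernstein and Loss \cite{BL}. For $m=n-1$ we symmetrize the section function instead of the body.

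Sections~\ref{sec:prelim} and~\ref{sec:reg} contain preliminaries and regularity. Section~\ref{sec:strips} treats strips, and Section~\ref{sec:fixed} classifies fixed points. Section~\ref{sec:critical} analyzes the affine index, and Section~\ref{sec:conv} proves Theorem~\ref{thm:main}.

\section{Preliminaries and the energy}\label{sec:prelim}

Unless stated otherwise, $n\ge3$, $2\le m\le n-1$ and $1<q\le n$. Integrals and norms on $\Sph$ and on $G(n,m)$ refer to the invariant probabilities. Functions on $\Sph$ are even and are extended to $\R^n\setminus\{0\}$ with homogeneity $-m$.

\subsection{The averaging operators}

Let $Af(\xi)$ be the mean of $f$ on $\Sph\cap\xi$. The adjoint $A^*$ averages over the planes through a point. Put
\[
 p=\frac nm,\qquad d=\frac{q-1}{p-1},\qquad
 Tf=\bigl\{A^*[(Af)^{q-1}]\bigr\}^{1/(p-1)}\quad(f\ge0).
\]
Then $T1=1$, $T$ is homogeneous of degree $d$, and $\rho_{\II K}^m$ is a constant multiple of $T(\rho_K^m)$. The star-shaped set $K_f=\{f\ge1\}\cup\{0\}$ has radial function $f^{1/m}$. Its volume is proportional to $\|f\|_p^p$, and $|K_f\cap\xi|_m$ is proportional to $Af(\xi)$.

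By \cite[Lemmas 3.1 and 3.2]{Lin}, the operator $\NN=A^*A$ has the kernel $\vartheta(1-\langle x,y\rangle^2)^{-(n-m)/2}$, with $\vartheta>0$. This kernel lies in $L^{n/(n-1)}$, so
\begin{equation}\label{eq:kernel}
 \NN h\ge\vartheta\int h\quad(h\ge0),\qquad \|\NN h\|_\infty\le C\|h\|_n .
\end{equation}
On spherical harmonics of degree $2k$, $\NN$ has the eigenvalue
\[
 \lambda_{2k}=\frac{(\frac12)_k(\frac{n-m}2)_k}{(\frac m2)_k(\frac{n-1}2)_k}.
\]
These numbers decrease strictly to zero, and $\lambda_2=(p-1)/(n-1)$. Thus $A$ and $A^*$ are compact on $L^2$. They are also contractions on $L^1$. By truncation, they map weakly convergent sequences in $L^r$, $r>1$, to convergent sequences in $L^1$.

\subsection{A multilinear formula}

The following identity is a form of Drury's \cite{Drury}; see \cite{DPP} for a sharp version of the resulting bound.

\begin{lemma}\label{lem:drury}
Let $1\le m<n$. For a Borel function $\kappa\ge0$ on $\R^n$ and an $(n-m)\times m$ matrix $t$, put
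\[
 \Lambda_\kappa(t)=\int_{(\R^n)^m}\prod_{i=1}^m\kappa(x_i)\prod_{j=1}^{n-m}\kappa\Bigl(\sum_it_{ji}x_i\Bigr)dx .
\]
There are $c>0$ and an integrable function $W$, independent of $\kappa$, such that
\[
 \int_{G(n,m)}\Bigl(\int_\xi\kappa\Bigr)^n=c\int\Lambda_\kappa(t)\,dt,\qquad
 \Lambda_\kappa(t)\le\|\kappa\|_1^m\|\kappa\|_\infty^{n-m}\,W(t).
\]
\end{lemma}
\begin{proof}
Let $\Delta$ be the $m$-volume of the parallelotope spanned by $x_1,\dots,x_m$, and $\xi$ their span. Then $\int_{\R^m}\kappa(\sum s_ix_i)\,ds=\Delta^{-1}\int_\xi\kappa$. The identity follows from the Blaschke--Petkantschin formula $\int_{(\R^n)^m}g=b\int_{G(n,m)}\int_{\xi^m}\Delta^{n-m}g$ \cite[Theorem 7.2.1]{SW}.

Among the $n$ arguments of $\kappa$, take as new variables the $m$ whose coefficient matrix has the largest absolute determinant. By Cauchy--Binet, the bound holds with $W=C\det(\mathrm{Id}+t^Tt)^{-n/2}$. This is $C\Lambda_\kappa$ for $\kappa=e^{-\pi|x|^2}$, so it is integrable by the identity.
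\end{proof}

Taking $\kappa=\one_{K_f}$ and using duality gives
\begin{equation}\label{eq:bounded}
 \|Af\|_q\le\|Af\|_n\le C\|f\|_p,\qquad \|Tf\|_p\le C\|f\|_p^d .
\end{equation}
Next fix $x\in\Sph$, and apply the lemma in $x^\perp$, with $(m-1)$-planes, to $\kappa(y)=|K_f\cap(y+\R x)|_1$. Since $\|\kappa\|_1=|K_f|$ and $\|\kappa\|_\infty\le2\|f\|_\infty^{1/m}$, we obtain
\begin{equation}\label{eq:linear}
 A^*[(Af)^{n-1}]\le C\|f\|_p^{n-p}\|f\|_\infty^{p-1}.
\end{equation}

Let $\gamma\in SL(n)$ act by $\gamma f(x)=f(\gamma^{-1}x)$. The spherical integral of a $(-n)$-homogeneous function is invariant, so $\gamma$ preserves $\|f\|_p$ and $\int f_1^{p-1}f_2$. By Lemma~\ref{lem:drury} it preserves $\int(Af)^n$, and by polarization it preserves $\int Af_1\cdots Af_n$. Hence $T$ commutes with $\gamma$ when $q=n$.

\subsection{The energy}

For $r>1$ and $s,t\ge0$ put $b_r(s,t)=(s^r-t^r)/r-t^{r-1}(s-t)$. Then $b_r(s,t)\asymp(s^{r/2}-t^{r/2})^2$. For nonnegative functions define
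\[
 \BB_r(g,f)=\int b_r(g,f),\qquad H(f,g)=\|f^{p/2}-g^{p/2}\|_2,\qquad
 J(f)=\frac{\|f\|_p^p}p-\frac{\|Af\|_q^q}q .
\]
On bounded subsets of $L^p$, convergence in $H$ and in $L^p$ are equivalent, and
\begin{equation}\label{eq:hell}
 \|f-g\|_p\le CH(f,g)^{\min(1,2/p)} .
\end{equation}
Adjointness gives the identity
\begin{equation}\label{eq:identity}
 J(f)-J(g)=\int\bigl((Tf)^{p-1}-f^{p-1}\bigr)(g-f)-\BB_p(g,f)+\BB_q(Ag,Af).
\end{equation}
For $g=Tf$ the first two terms on the right add up to $\BB_p(f,Tf)$. Therefore
\begin{equation}\label{eq:descent}
 J(f)-J(Tf)\ge cH(f,Tf)^2 .
\end{equation}

\begin{lemma}[Normalized orbits]\label{lem:normal}
Let $d>1$. Every positive continuous $f$ has a multiple $f_0$ such that $f_k=T^kf_0$ satisfies $c\le\|f_k\|_p\le C$ for all $k$. Moreover, $J(f_k)$ decreases to a finite limit $J_\infty$, and $\|f_{k+1}-f_k\|_p\to0$.
\end{lemma}
\begin{proof}
Put $\mathcal E(g)=\|Ag\|_q/\|g\|_p$. H\"older's inequality gives
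\[
 \|Ag\|_q^q\le\|g\|_p\|Tg\|_p^{p-1},\qquad \|Tg\|_p^p\le\|ATg\|_q\|Ag\|_q^{q-1}.
\]
Hence $\mathcal E(Tg)\ge\mathcal E(g)$, as in \cite[Lemma 7.1]{Lin}. The first inequality also gives $\|Tg\|_p\ge\mathcal E(g)^{q/(p-1)}\|g\|_p^d$. With \eqref{eq:bounded}, the numbers $\beta_k=\log\|T^{k+1}f\|_p-d\log\|T^kf\|_p$ are therefore bounded. They do not change when $f$ is rescaled. Choose $\log\|f_0\|_p=-\sum_{j\ge0}d^{-j-1}\beta_j$. Then $\log\|f_k\|_p=-\sum_{j\ge0}d^{-j-1}\beta_{k+j}$ is bounded. The rest follows from \eqref{eq:descent} and \eqref{eq:hell}.
\end{proof}

\section{Boundedness and smoothness}\label{sec:reg}

\begin{lemma}[Uniform bounds]\label{lem:bound}
Let $d>1$, and let $\mathcal F$ be a precompact family of nonnegative functions in $L^p$. Suppose that every member, except possibly one bounded function, is the image of a member under $T$. Then $\mathcal F$ is bounded in $L^\infty$.
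\end{lemma}
\begin{proof}
Put $e(M)=\sup_{\mathcal F}\|(f-M)_+\|_p$, so that $e(M)\to0$ as $M\to\infty$. For $M\ge1$, Jensen's inequality and \eqref{eq:linear} give $T(\min(f,M))\le CM$ on $\mathcal F$. Hence, for some $C_1\ge2$,
\[
 Tf\le C_1M+C\,T\bigl((f-M)_+\bigr).
\]
By \eqref{eq:bounded}, $e(C_1M)\le Ce(M)^d$ for all large $M$. Starting from a large $M_1$, we get $e(C_1^jM_1)\le C2^{-d^j}$. Thus $\mathcal F$ is bounded in every $L^r$, $r<\infty$. Finally, $(Tf)^{p-1}\le(\NN f^{n-1})^{(q-1)/(n-1)}$, which is uniformly bounded by \eqref{eq:kernel}.
\end{proof}

We record two further consequences of \eqref{eq:kernel}. If $0\le f\le M$, then
\begin{equation}\label{eq:lower}
 (Tf)^{p-1}\ge M^{q-n}(\NN f)^{n-1}\ge M^{q-n}\Bigl(\vartheta\int f\Bigr)^{n-1}.
\end{equation}
If $M^{-1}\le f,g\le M$, the mean value theorem gives
\begin{equation}\label{eq:lip}
 |Tf-Tg|\le C_MA^*|A(f-g)|\le C_M'\|f-g\|_n .
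\end{equation}

\begin{proposition}[Smoothness]\label{prop:smooth}
Let $d>1$. Every nonzero nonnegative $f\in L^p$ with $Tf=f$ is positive and $C^\infty$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:bound} and \eqref{eq:lower}, $f$ is bounded above and away from zero. Let $R_t$ be the rotation by the angle $t$ in a coordinate plane, and put $\delta_t\eta=(\eta\circ R_t-\eta)/t$. We claim that $\eta\in L^\infty$ is Lipschitz if, for all these groups and $0<t<1$,
\begin{equation}\label{eq:quot}
 |\delta_t\eta|\le C\bigl(A^*|A\delta_t\eta|+1\bigr).
\end{equation}
Let $P_j$ be the projection onto the harmonics of degree less than $2j$. Then
\[
 \|A\delta_t\eta\|_2\le\lambda_{2j}^{1/2}\|\delta_t\eta\|_2+\|\delta_tP_j\eta\|_2 ,
\]
and the last term is bounded in $t$. Taking $j$ large, \eqref{eq:quot} shows that $\|\delta_t\eta\|_2$ is bounded. Then \eqref{eq:quot} and \eqref{eq:kernel} give $\|\delta_t\eta\|_\infty\le C\|\delta_t\eta\|_\infty^{1-2/n}+C$, which proves the claim.

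By \eqref{eq:lip}, the claim applies to $f$. Suppose $f\in W^{k,\infty}$ with $k\ge1$, and let $\eta$ be a $k$-fold derivative of $f$ along rotation fields. These fields commute with $A$ and $A^*$. Differentiating $f=Tf$ therefore gives $\eta=aA^*(bA\eta)+\zeta$, where $a=df^{2-p}$, $b=(Af)^{q-2}$, and $\zeta$ involves only derivatives of order less than $k$. Since $a,b,\zeta$ are Lipschitz, $\eta$ satisfies \eqref{eq:quot}. Hence $f\in W^{k+1,\infty}$.
\end{proof}

\section{Monotonicity for families of strips}\label{sec:strips}

A \emph{strip} in $\R^m$ is a set $S=\{a:|\langle a,y\rangle-w|\le\ell\}$ with $y\ne0$ and $\ell>0$. Let $S^\tau$ be obtained by replacing $w$ with $\tau w$.

\begin{proposition}[Strip monotonicity]\label{prop:strips}
Let $\mu$ be a finite measure on strips, and put $Q_\tau=\int\one_{S^\tau}\,d\mu(S)$. Suppose that $q$ is a positive integer, or that $m=2$ and $q\ge2$ is real. Then, for every $r>0$, the function $\tau\mapsto\int_{|a|<r}Q_\tau^q\,da$ is nonincreasing on $[0,\infty)$.
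\end{proposition}

For integer $q$ this is the classical argument of \cite{BLL}. The integral is a mixture of the volumes
\begin{equation}\label{eq:brunn}
 |\{|a|<r\}\cap S_1^\tau\cap\dots\cap S_q^\tau| .
\end{equation}
These are parallel sections of a symmetric convex set in the variables $(a,\tau)$, and they decrease by Brunn's theorem. The rest of this section treats $m=2$.

\subsection{Two-colored crossings}

The next count uses circular sequences, as do the bounds for $({\le}k)$-edges in \cite{LVWW}. A bound of the same size for fixed colors appears in \cite{BOP}.

\begin{lemma}\label{lem:count}
Consider $N$ planar strips symmetric about the origin, with no two parallel and no three boundary lines concurrent. Color one boundary line of each strip red and the other blue. For $0\le k\le N-1$, at least $k(k+1)$ red--blue crossing points lie outside at most $k-1$ of the strips.
\end{lemma}
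\begin{proof}
Rotate a ray from the origin through a half-turn, starting in a generic direction. At each time, order the strips by the distance at which the ray leaves them, and give each strip the color of the line through which it leaves. Each strip changes color exactly once, when it is parallel to the ray and hence last. The final order equals the initial one.

The order changes by swaps of neighbors. A swap of positions $j$ and $j+1$ corresponds to an antipodal pair of crossing points lying outside exactly $j-1$ strips. It suffices to find $k(k+1)/2$ swaps of differently colored strips with $j\le k$.

We use induction on $k$, the case $k=0$ being empty. Let $S$ be the strip which is first initially, say red. Deleting $S$ and applying the inductive hypothesis gives $k(k-1)/2$ such swaps, with $j\le k-1$ in the order of the remaining strips.

To find $k$ more, let $\mathcal A$ be the set of strips which precede $S$ and occupy one of the first $k$ positions. Its members never change color while they belong to it. It changes only when $S$ takes part in a swap with $j\le k$, or when positions $k$ and $k+1$ are swapped ahead of $S$. Neither kind of swap has been counted yet.

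The set $\mathcal A$ is empty at the start and at the end. When $S$ changes color, $\mathcal A$ has $k$ members, say $b$ of them blue. Before that moment $S$ is red, so the number of blue members changes only at swaps of different colors, by one each time. This gives at least $b$ swaps. Afterwards $S$ is blue, and counting red members gives at least $k-b$ further swaps.
\end{proof}

\subsection{Integration over midpoints}

For an integer $h\ge2$, define $\varphi_h(x)=\binom{x-h+2}2$ for integers $x\ge h$, and $\varphi_h(x)=0$ for $x<h$. Then $\varphi_h(x)-\varphi_h(x-1)=(x-h+1)_+$.

\begin{lemma}\label{lem:planar}
For planar strips $S_1,\dots,S_N$, no two parallel, the function $\int_{\R^2}\varphi_h\bigl(\sum_i\one_{S_i^\tau}\bigr)$ is nonincreasing in $\tau\ge0$.
\end{lemma}
\begin{proof}
Fix unit normals $y_i$, and put $Q=\sum\one_{S_i}$ and $\Phi=\int\varphi_h(Q)$. The function $\Phi$ is a linear combination of areas of polygons. It is $C^1$ and homogeneous of degree $2$ in the parameters $(w_i,\ell_i)$. We must show $\sum w_i\partial_{w_i}\Phi\le0$. By Euler's relation this is equivalent to
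\begin{equation}\label{eq:planar}
 2\Phi\le\sum_i\ell_i\,\partial_{\ell_i}\Phi=\sum_i\ell_i\int_{\partial S_i}(Q-h+1)_+ .
\end{equation}
By continuity we may assume that no three boundary lines are concurrent.

Call $(v,v')$ a \emph{good pair} if $v\in\partial S_i$ and $v'\in\partial S_j$ for some $i\ne j$, and at least $h$ strips, including $S_i$ and $S_j$, contain both points. Let $B(o)$ be the number of good pairs with midpoint $o$.

For each $S_i\ni o$, the strip $S_i\cap(2o-S_i)$ is symmetric about $o$. It is bounded by one line of $\partial S_i$, which we color red, and by the reflection of that line, which we color blue. For almost every $o$ these strips are in general position. Indeed, the distances of the lines from $o$ are locally affine in $o$, and a concurrency persists on an open set only if three original lines are concurrent. A red--blue crossing $v$ lying in at least $h$ of these strips gives the good pair $(v,2o-v)$. Lemma~\ref{lem:count}, with $k=Q(o)-h+1$ when this is positive, yields
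\[
 B(o)\ge2\varphi_h(Q(o)).
\]

Now integrate over $o$. On $\partial S_i\times\partial S_j$ the midpoint map has Jacobian $\frac14|\det(y_i,y_j)|$, and $|\det(y_i,y_j)|\,dv'=ds$ for $s=\langle v',y_i\rangle$. The variable $s$ ranges over an interval of length $2\ell_i$. Fix $v\in\partial S_i$ and a generic $s$. The $Q(v)-1$ other strips containing $v$ cut intervals on the line $\langle\cdot,y_i\rangle=s$. In a good pair, $v'$ is an endpoint of one of these intervals and lies in at least $h-1$ of them. This excludes the first $h-2$ left endpoints and the last $h-2$ right endpoints. So there are at most $2(Q(v)-h+1)_+$ choices of $v'$, and
\[
 2\Phi\le\int B\le\frac14\sum_i2\ell_i\int_{\partial S_i}2(Q-h+1)_+ .
\]
This is \eqref{eq:planar}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strips} for $m=2$]
First let $Q_\tau=\sum_{i=1}^N\one_{S_i^\tau}$. Let $P$ be a polygon which is the intersection of $k$ centered strips. Add $N+1$ copies of each of them to the family, and replace $h$ by $h+(N+1)k$. The integral in Lemma~\ref{lem:planar} becomes $\int_P\varphi_h(Q_\tau)$. Parallel strips are handled by perturbing the normals. The integrand keeps a bounded support, since each point of it lies in some copy of every added strip. Approximating the disc by polygons shows that $\int_{|a|<r}\varphi_h(Q_\tau)$ is nonincreasing.

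For $q\ge2$, the second and third differences of $x^q$ on the nonnegative integers are nonnegative. The third difference of $\varphi_h$, $h\ge3$, is the indicator of $\{h-3\}$. Hence $x^q=x+\sum_{h\ge2}c_h\varphi_h(x)$ with $c_h\ge0$. The term $x$ is covered by the integer case. This proves the assertion for finite families. For general $\mu$, sample $N$ strips independently from the normalized measure, and use the law of large numbers and bounded convergence.
\end{proof}

\section{Fixed-point rigidity}\label{sec:fixed}

\subsection{The infinitesimal Steiner variation}

Let $f$ be smooth and positive, and fix $u\in\Sph$. For $\theta\in\Sph\cap u^\perp$ put $\psi_\theta(s)=f(\theta+su)$. Then $\psi_\theta\asymp(1+|s|)^{-m}$ and $|\psi_\theta'|\le C(1+|s|)^{-m-1}$.

If $\psi_\theta'(s)\ne0$, then $s$ is an endpoint of a component $I=(s_I^-,s_I^+)$ of $\{\psi_\theta>\psi_\theta(s)\}$. Let $w_I$ be its midpoint and $\ell_I$ its half-length, and put
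\begin{equation}\label{eq:dot}
 \dot\psi_\theta(s)=-w_I\psi_\theta'(s)=-s\psi_\theta'(s)-\ell_I|\psi_\theta'(s)| .
\end{equation}
Set $\dot\psi_\theta(s)=0$ if $\psi'_\theta(s)=0$. Since $|w_I|\le C(1+|s|)$, the formula $\dot f(\theta+su)=\dot\psi_\theta(s)$ defines an even $(-m)$-homogeneous function which is bounded on $\Sph$. The coarea formula gives
\begin{equation}\label{eq:coarea}
 \int_\R\chi(s,\psi_\theta(s))\,\dot\psi_\theta(s)\,ds
 =\int_0^\infty\sum_Iw_I\bigl[\chi(s_I^+,t)-\chi(s_I^-,t)\bigr]dt
\end{equation}
whenever $\chi$ is bounded on the graph of $\psi_\theta$. Here $I$ runs over the components of $\{\psi_\theta>t\}$.

For $E\in G(u^\perp,m)$ and $a\in E$, let $\xi(E,a)=\{y+\langle a,y\rangle u:y\in E\}$. In these coordinates Haar measure is $c(1+|a|^2)^{-n/2}\,da\,dE$ \cite[Lemma 4.1]{Lin}. Put
\[
 Q(a)=\int_{\Sph\cap E}\psi_\theta(\langle a,\theta\rangle)\,d\theta,\qquad
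 \dot Q(a)=\int_{\Sph\cap E}\dot\psi_\theta(\langle a,\theta\rangle)\,d\theta .
\]
By the area formula, $Q(a)=c(1+|a|^2)^{-1/2}Af(\xi(E,a))$, and likewise for $\dot Q$ and $A\dot f$. Therefore
\begin{equation}\label{eq:graph}
 \int(Af)^{q-1}A\dot f=c\int_{G(u^\perp,m)}\int_EQ^{q-1}\dot Q\,(1+|a|^2)^{(q-n)/2}\,da\,dE ,
\end{equation}
with absolute convergence.

\begin{lemma}[Sign and equality]\label{lem:variation}
Suppose that $q$ is an integer, or that $m=2$ and $q\ge2$. Then the integral \eqref{eq:graph} is nonpositive. If it vanishes for every $u$, then $K_f$ is a centered ball when $q<n$ and a centered ellipsoid when $q=n$.
\end{lemma}
\begin{proof}
\textbf{1. The sign.} Fix $E$. Give the strips $\{a\in E:\langle a,\theta\rangle\in\overline I\}$ the measure $\mu=d\theta\,dt\times(\text{counting measure on }I)$, with $I$ as in \eqref{eq:coarea}. Its mass is $\frac12\iint|\psi_\theta'|<\infty$, and $\int|w_I|\,d\mu=\frac12\iint|\dot\psi_\theta|<\infty$. Also $Q_1=Q$ almost everywhere.

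Let $\chi_\theta(s)$ be the integral of $Q^{q-1}$ over $\{|a|<r,\ \langle a,\theta\rangle=s\}$. This function is bounded and continuous, and
\[
 \int_{|a|<r}Q^{q-1}Q_\tau=\int\Bigl(\int_{I+(\tau-1)w_I}\chi_\theta\Bigr)d\mu .
\]
By dominated convergence and \eqref{eq:coarea}, the derivative at $\tau=1$ is
\[
 D_E(r)=\int_{|a|<r}Q^{q-1}\dot Q\,da .
\]
For $\tau>1$, convexity and Proposition~\ref{prop:strips} give
\begin{equation}\label{eq:convex}
 q\int_{|a|<r}Q^{q-1}(Q_\tau-Q)\le\int_{|a|<r}(Q_\tau^q-Q^q)\le0 .
\end{equation}
Hence $D_E(r)\le0$. The inner integral in \eqref{eq:graph} is $\lim_{r\to\infty}D_E(r)$ if $q=n$. If $q<n$, it is the integral of $D_E(r)$ against a strictly positive density on $(0,\infty)$. This proves the sign.

\textbf{2. Equality for $q<n$.} For almost every $E$, the continuous function $D_E$ vanishes identically. By \eqref{eq:dot}, $\limsup_{s\to0}\dot\psi_\theta(s)\le0$. The inequality is strict if $\psi_\theta'(0)\ne0$, because $\ell_I$ then stays away from zero. If this happened for some $\theta\in E$, it would happen on an open set of such $\theta$. Fatou's lemma would give $\limsup_{a\to0}\dot Q(a)<0$, and so $D_E(r)<0$ for small $r$. Hence $\partial_uf=0$ on almost every $E$, and by continuity on $u^\perp$. As $u$ is arbitrary, $f$ is constant on $\Sph$.

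\textbf{3. Equality for $q=n$.} As in \cite{MSY}, we show that the midpoints of central chords are coplanar. For small $y\in u^\perp$, the chord $\{s:f(y+su)>1\}$ is a single interval. Its midpoint $w(y)$ and half-length $\ell(y)$ are smooth, with $w(0)=0$ and $\ell(0)>0$. The substitution $y=t^{1/m}\theta$ identifies the corresponding part of $\mu$ with the measure $m\,dy$ on the strips $|\langle a,y\rangle-w(y)|\le\ell(y)$.

Put $\beta=1/(m-\frac12)$. Let $y_1,\dots,y_m$ be a basis of $E$ in a small fixed ball about $0$, and let $y_0=\sum\beta_iy_i$ with all $\beta_i$ near $\beta$. Set
\[
 e=\sum\beta_i\ell(y_i)-\ell(y_0),\qquad \Delta=w(y_0)-\sum\beta_iw(y_i).
\]
Then $e$ is close to $\beta\ell(0)/2$, and $\Delta$ is small. For $1\le\tau\le2$, the moved strips of $y_1,\dots,y_m$ intersect in a parallelepiped, from which the moved strip of $y_0$ removes two opposite corner simplices. The remaining volume is
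\[
 V_0-V_1\bigl[(e+\tau\Delta)^m+(e-\tau\Delta)^m\bigr],
\]
with $V_0,V_1>0$ independent of $\tau$. Its derivative is negative if $\Delta\ne0$.

Suppose that $\Delta\ne0$ for one such tuple, and hence on a compact neighborhood of it. Choose the remaining $n-m-1$ vectors so close to $0$ that their strips contain all these parallelepipeds. We obtain a set of $n$-tuples of positive measure on which \eqref{eq:brunn} decreases at a uniform rate for $1\le\tau\le2$, for all large $r$. No other tuple gives an increase. By \eqref{eq:convex}, $\lim_{r\to\infty}D_E(r)<0$.

Equality therefore forces $w(\beta\sum y_i)=\beta\sum w(y_i)$ for small bases of almost every $E$. By continuity this holds for all small $y_i\in u^\perp$. In particular $w(\beta y)=\beta w(y)$. Since $\beta<1$ and $w$ is differentiable at $0$, iteration shows that $w$ agrees near $0$ with a linear form, which we also call $w$.

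Reflect the chords in their midpoints, and then reflect in the origin. The resulting linear map fixes $u$, acts as $-\mathrm{Id}$ on the hyperplane $\Pi=\{y+w(y)u:y\in u^\perp\}$, and preserves $\partial K_f$ near the ray through $u$. Thus $P=f^{-2/m}$ satisfies $P(u+v)=P(u-v)$ for small $v\in\Pi$, and $D^3P(u)$ vanishes on $\Pi$. Since $P$ is $2$-homogeneous, also $D^3P(u)[u,\cdot,\cdot]=0$. Hence $D^3P(u)=0$ for every $u$, and $P$ is a quadratic form.
\end{proof}

\subsection{The classification}

\begin{theorem}[Solutions of finite volume]\label{thm:fixed}
Let $q>p$ be admissible, and let $f\in L^p$ be nonzero and nonnegative with $Tf=f$. If $q<n$, then $f=1$. If $q=n$, then $f=\gamma1=|\gamma^{-1}x|^{-m}$ for some $\gamma\in SL(n)$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:smooth}, $f$ is smooth and positive. It suffices to determine the shape of $K_f$, since $d\ne1$ then fixes the scale. For a $(-n)$-homogeneous function $\Psi$ we use the formula $\int_{\Sph}\Psi=c\iint\Psi(\theta+su)\,ds\,d\theta$.

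If Lemma~\ref{lem:variation} applies, then \eqref{eq:coarea} with $\chi(s,t)=t^{p-1}$ gives, for every $u$,
\[
 \int(Af)^{q-1}A\dot f=\int f^{p-1}\dot f=c\iint\psi_\theta^{p-1}\dot\psi_\theta\,ds\,d\theta=0 ,
\]
and we are done. This covers integer $q$. It also covers $m=2$, $n\ge4$, where $q>p\ge2$.

It remains to treat $m=n-1$ and $q<n$. Identify hyperplanes with their unit normals, so that $A^*=A$. The smooth positive function $g=(Af)^{q-1}$ satisfies $f=(Ag)^{n-1}$, and therefore $A[(Ag)^{n-1}]=g^{1/(q-1)}$. Apply Lemma~\ref{lem:variation} to $g$ with the integer exponent $n$, and put $\kappa=(n-q)/(q-1)>0$. The function $|x|^\kappa g^{1/(q-1)}\dot g$ is $(-n)$-homogeneous, so \eqref{eq:coarea} gives
\[
 0\ge\int g^{1/(q-1)}\dot g
 =c\iint t^{1/(q-1)}\sum_Iw_I\Bigl[\bigl(1+(s_I^+)^2\bigr)^{\kappa/2}-\bigl(1+(s_I^-)^2\bigr)^{\kappa/2}\Bigr]dt\,d\theta .
\]
Each summand is positive unless $w_I=0$. Hence $\dot g=0$ almost everywhere, for every $u$. Lemma~\ref{lem:variation} with the exponent $2<n$ shows that $g$ is constant, and then so is $f$.
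\end{proof}

\section{The affine index: exclusion of splitting}\label{sec:critical}

In this section $q=n$, and $(f_k)$ is a normalized orbit as in Lemma~\ref{lem:normal}.

\subsection{Concentration on an ellipsoid}

For hyperplanes, a much more precise result of the following kind is due to Christ \cite{ChristQ}.

\begin{lemma}\label{lem:inverse}
For every $\eps>0$ there is $c>0$ with the following property. If $f\ge0$, $\|f\|_p=1$ and $\|Af\|_n\ge\eps$, then $\int\gamma f\ge c$ for some $\gamma\in SL(n)$.
\end{lemma}
\begin{proof}
Constants may depend on $\eps$. Let $K$ be the dilate of $K_f$ of volume $1$. By Lemma~\ref{lem:drury} there is $R>1$ such that $\Lambda_{\one_K}$ has integral at least $c$ over the matrices with all entries in $\Omega=\{s:R^{-1}\le|s|\le R\}$.

Let $x_i$ be uniform in $K$ and $s_i$ uniform in $\Omega$, all independent, and let $\psi$ be the density of $s_1x_1$. It is even, bounded by $R^n$, and supported in $RK$. Discarding all but one of the last $n-m$ factors of $\Lambda_{\one_K}$ gives $\int_K\psi^{*m}\ge c$. By Cauchy--Schwarz and Plancherel, $\|\widehat\psi\|_{2m}\ge c$. Since $\|\widehat\psi\|_2\le C$ and $2<2m<2n+2$, H\"older's inequality yields
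\[
 \int\psi\,\psi^{*(2n+1)}=\|\widehat\psi\|_{2n+2}^{2n+2}\ge c .
\]

Given $x_1,\dots,x_{2n+1}$, choose the $n$ of them with the largest absolute determinant, and let $P$ be the sum of the corresponding segments $[-x_i,x_i]$. By Cramer's rule, $P$ contains all the $x_i$. So the conditional density of $\sum s_ix_i$ is supported in $(2n+1)RP$, and it is at most $C/|P|$. Hence
\[
 c\le\mathbb E\min\Bigl\{R^n,\ C\,\frac{|K\cap(2n+1)P|}{|P|}\Bigr\}.
\]
An independent uniform point of $K$ falls in a set of volume at most $\delta$ with probability at most $\delta$. Therefore $\mathbb P(|P|\le\delta)\le\binom{2n+1}n\delta$. Taking $\delta$ small, we find $P$ with $|P|\ge\delta$ and $|K\cap(2n+1)P|\ge c|P|$. In particular $|P|\le C$.

Choose $\gamma\in SL(n)$ taking $P$ to a cube. Then $\gamma K$ meets a centered ball of radius $C$ in volume at least $c$. Thus $c\le\int\min(\rho_{\gamma K},C)^n\le C^{n-m}\int\rho_{\gamma K}^m$.
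\end{proof}

\subsection{Decomposition into ellipsoids}

An \emph{$L$-cluster} is a sequence of functions
\[
 \Sigma_k=\Bigl(\sum_{j=1}^LU_{j,k}^p\Bigr)^{1/p},\qquad U_{j,k}=a_{j,k}\,\gamma_{j,k}1,
\]
where $a_{j,k}\to1$ and $\gamma_{i,k}^{-1}\gamma_{j,k}\to\infty$ in $SL(n)$ for $i\ne j$. We often omit the index $k$. If $\gamma\to\infty$, then $\gamma1\to0$ in measure, and hence in $L^1$. Since $A^*[(AU_i)^{n-1}]=a_i^{n-p}U_i^{p-1}$, it follows that, for $i\ne j$,
\begin{equation}\label{eq:orth}
 \int U_i^{p-1}U_j\to0,\qquad \int(AU_i)^{n-1}AU_j\to0 .
\end{equation}
In particular $\|\min(U_i,U_j)\|_p\to0$. So $\Sigma$, $\sum U_j$ and $\max U_j$ differ by $o(1)$ in $L^p$.

\begin{lemma}\label{lem:decomp}
Every subsequence of $(f_k)$ has a further subsequence along which $\|f_k-\Sigma_k\|_p\to0$ for some $L$-cluster. Moreover $J_\infty=LJ(1)$.
\end{lemma}
\begin{proof}
Suppose that $g_k=\gamma_k^{-1}f_k$ converges weakly in $L^p$ to $g$. By compactness of $A$, $Ag_k\to Ag$ in measure, so $(Ag_k)^{n-1}\to(Ag)^{n-1}$ weakly in $L^{n/(n-1)}$. By compactness of $A^*$, $Tg_k\to Tg$ in measure. Since $\|Tg_k-g_k\|_p\to0$, we get $g=Tg$ and $g_k\to g$ in measure. By Theorem~\ref{thm:fixed}, $g=0$ or $g=\gamma1$.

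Consider, along further subsequences, $L$-clusters with $a_j=1$ such that $\gamma_{j,k}^{-1}f_k\to1$ in measure for each $j$. We allow $L=0$. Bounded convergence gives $\|(U_j-f_k)_+\|_p\to0$, hence $\|(\Sigma_k-f_k)_+\|_p\to0$. So $L\le\sup\|f_k\|_p^p$, and we may take $L$ maximal.

Put $r_k=(f_k-\Sigma_k)_+$, and suppose that $\|r_k\|_p\ge c$ along a subsequence. Then
\[
 c^p\le\int r_kf_k^{p-1}=\int Ar_k\,(Af_k)^{n-1}+o(1)\le C\|Ar_k\|_n+o(1).
\]
Lemma~\ref{lem:inverse} gives $\gamma_k$ with $\int\gamma_k^{-1}r_k\ge c'$. On the other hand, $\gamma_{j,k}^{-1}r_k\le(\gamma_{j,k}^{-1}f_k-1)_+\to0$ in $L^1$. Therefore $\gamma_{j,k}^{-1}\gamma_k\to\infty$ for every $j$. A weak limit of $\gamma_k^{-1}f_k$ is nonzero, so it equals some $\gamma1$. Adjoining $\gamma_k\gamma$ to the cluster contradicts maximality.

Thus $\|f_k-\Sigma_k\|_p\to0$. Finally $\|f_k\|_p^p\to L$ and $\|Af_k\|_n^n=\int f_kf_{k+1}^{p-1}\to L$, which gives $J_\infty=LJ(1)$.
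\end{proof}

\subsection{Transversal convexity}

We now choose the cluster by best approximation, as Bianchi and Egnell \cite{BE} do for one bubble.

\begin{lemma}\label{lem:convex}
Let $\lambda_4/\lambda_2<\omega<1$. If $\|f_k-\Sigma_k^0\|_p\to0$ for an $L$-cluster $\Sigma_k^0$, then there is an $L$-cluster $\Sigma_k$ such that, for large $k$,
\[
 \BB_n(A\Sigma_k,Af_k)\le\omega\,\BB_p(\Sigma_k,f_k).
\]
\end{lemma}
\begin{proof}
\textbf{1. Orthogonality.} Let $\gamma_j^0$ be the group elements of $\Sigma^0$. Minimize $H(f,\Sigma)$ over all $\Sigma=(\sum U_j^p)^{1/p}$ with $U_j=\gamma_j^0\bigl(\langle S_jx,x\rangle^{-m/2}\bigr)$. Here each $S_j$ ranges over a fixed compact neighborhood of $\mathrm{Id}$ in the positive definite matrices. The minimum $\eps=\eps_k$ tends to zero, and we may assume it is positive. Then $\|\Sigma-\Sigma^0\|_p\to0$, and applying $(\gamma_j^0)^{-1}$ shows that $S_j\to\mathrm{Id}$. So the minimizers are eventually interior, and they form a cluster with $U_j=a_j\gamma_j1$.

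Let $\mathfrak m$ and $\mathfrak n$ be the measures with densities $\Sigma^p$ on $\Sph$ and $(A\Sigma)^n$ on $G(n,m)$. Define $0$-homogeneous functions
\[
 \zeta=f/\Sigma-1,\qquad z=(f/\Sigma)^{p/2}-1,
\]
so that $\|z\|_{L^2(\mathfrak m)}=\eps$. Differentiation in $S_j$ gives
\begin{equation}\label{eq:perp}
 \int_{\Sph}(z\circ\gamma_j)\,Y=0\quad\text{for every quadratic form }Y .
\end{equation}

\textbf{2. Reduction to a quadratic form.} Put $\mathcal Mh=A(\Sigma h)/A\Sigma$. For $\delta>0$,
\[
 b_n(s,t)\le\Bigl(\frac{n-1}2+\delta\Bigr)s^{n-2}(s-t)^2+C_\delta|s-t|^n .
\]
By \eqref{eq:bounded} and \eqref{eq:hell}, $\|A(f-\Sigma)\|_n^n\le C\eps^{\min(n,2m)}=o(\eps^2)$. Hence
\begin{equation}\label{eq:Bn}
 \BB_n(A\Sigma,Af)\le\Bigl(\frac{n-1}2+\delta\Bigr)\|\mathcal M\zeta\|_{L^2(\mathfrak n)}^2+o(\eps^2).
\end{equation}

\textbf{3. Removal of large values.} By \eqref{eq:bounded}, $\mathcal M$ is bounded from $L^p(\mathfrak m)$ to $L^n(\mathfrak n)$. It is bounded from $L^1(\mathfrak m)$ to $L^1(\mathfrak n)$, because
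\[
 A^*[(A\Sigma)^{n-1}]\le C\sum_jA^*[(AU_j)^{n-1}]\le C\Sigma^{p-1}.
\]
Both bounds are uniform in $k$. By Riesz--Thorin, $\mathcal M$ is uniformly bounded from $L^s(\mathfrak m)$ to $L^2(\mathfrak n)$ for $s=2(n-1)/(n+m-2)$. Note that $s<2$ and $s\le p$.

Fix $M>1$ and put $v=\frac2{p\eps}\,z\,\one_{\{|z|\le M\eps\}}$. Where $|z|\le M\eps$ we have $\zeta=\eps v+O(M^2\eps^2)$. Everywhere, $|\zeta|^s\le C(|z|^s+z^2)$. Also $\int_{|z|>M\eps}|z|^s\,d\mathfrak m\le M^{s-2}\eps^s$. Consequently
\begin{equation}\label{eq:tail}
 \|\mathcal M(\zeta-\eps v)\|_{L^2(\mathfrak n)}\le C\|\zeta-\eps v\|_{L^s(\mathfrak m)}\le\bigl(CM^{1-2/s}+o(1)\bigr)\eps .
\end{equation}

\textbf{4. The bounded part.} We have $|v|\le2M$ and $\|\mathcal Mv\|_{L^2(\mathfrak n)}^2=\int(A\Sigma)^{n-2}(A(\Sigma v))^2$. Replace $\Sigma$ by $\sum U_j$, at a cost of $o(1)$, and expand. Every mixed term is at most $4M^2\sum_{i\ne j}\int(AU_i)^{n-1}AU_j$, which tends to zero by \eqref{eq:orth}. Let $v_j$ be the restriction of $v\circ\gamma_j$ to $\Sph$. By $SL(n)$ invariance,
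\[
 \|\mathcal Mv\|_{L^2(\mathfrak n)}^2=\sum_j\|Av_j\|_2^2+o(1),\qquad
 \|v\|_{L^2(\mathfrak m)}^2=\sum_j\|v_j\|_2^2+o(1).
\]
By \eqref{eq:perp}, $|\int v_jY|\le C\|Y\|_\infty/M$. So the components of $v_j$ of degrees $0$ and $2$ have norm at most $C/M$, and
\begin{equation}\label{eq:gap}
 \|\mathcal Mv\|_{L^2(\mathfrak n)}^2\le\lambda_4\|v\|_{L^2(\mathfrak m)}^2+CM^{-2}+o(1).
\end{equation}

\textbf{5. Conclusion.} We have $\BB_p(\Sigma,f)\ge c\eps^2$ and $\|v\|_{L^2(\mathfrak m)}\le2$. Taylor's formula on $\{|z|\le M\eps\}$ gives
\[
 \BB_p(\Sigma,f)\ge\Bigl(\frac{p-1}2-o(1)\Bigr)\eps^2\|v\|_{L^2(\mathfrak m)}^2 .
\]
Combine this with \eqref{eq:Bn}--\eqref{eq:gap}. Letting $k\to\infty$, and then $M\to\infty$ and $\delta\to0$, we obtain
\[
 \limsup_k\frac{\BB_n(A\Sigma,Af)}{\BB_p(\Sigma,f)}\le\frac{(n-1)\lambda_4}{p-1}=\frac{\lambda_4}{\lambda_2}.\qedhere
\]
\end{proof}

\subsection{A one-sided gradient inequality}

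\begin{proposition}\label{prop:gradient}
There is $C$ such that $J(f_k)-J_\infty\le CH(f_k,f_{k+1})^2$ for all large $k$. Consequently $f_k$ converges in $L^p$, at a geometric rate, to $\gamma1$ for some $\gamma\in SL(n)$.
\end{proposition}
\begin{proof}
It suffices to show that every subsequence has a further subsequence on which the inequality holds with some constant. Use Lemma~\ref{lem:decomp}, and take $\Sigma=\Sigma_k$ from Lemma~\ref{lem:convex}. By Minkowski's inequality and $p<n$,
\[
 A\Sigma\ge\Bigl(\sum(AU_j)^p\Bigr)^{1/p}\ge\Bigl(\sum(AU_j)^n\Bigr)^{1/n}.
\]
The function $a^p/p-a^n/n$ is maximal at $a=1$. Hence
\[
 J(\Sigma)\le\sum_jJ(U_j)=\sum_j\Bigl(\frac{a_j^p}p-\frac{a_j^n}n\Bigr)\le LJ(1)=J_\infty .
\]
By \eqref{eq:identity} and Lemma~\ref{lem:convex},
\begin{equation}\label{eq:almost}
 J(f_k)-J_\infty\le\int(f_{k+1}^{p-1}-f_k^{p-1})(\Sigma-f_k)-cH(f_k,\Sigma)^2 .
\end{equation}
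Pointwise, put $a=f_k^{p/2}$, $s=|f_{k+1}^{p/2}-a|$, $t=|\Sigma^{p/2}-a|$ and $\kappa=1-2/p\in(-1,1)$. The integrand vanishes if $st=0$, and otherwise it is at most
\[
 Cst\Bigl(\frac{a+s}{a+t}\Bigr)^{\kappa}\le Cst\max\Bigl(\frac st,\frac ts\Bigr)^{|\kappa|}\le ct^2+C's^2
\]
by Young's inequality, with $c$ as in \eqref{eq:almost}. This proves the first assertion.

With \eqref{eq:descent} we get $J(f_k)-J_\infty\le C(J(f_k)-J(f_{k+1}))$. So $J(f_k)-J_\infty$ decays geometrically, and by \eqref{eq:descent} and \eqref{eq:hell} so does $\|f_{k+1}-f_k\|_p$. The limit is a nonzero fixed point, and Theorem~\ref{thm:fixed} identifies it.
\end{proof}

\section{Convergence of the iterates}\label{sec:conv}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After one step the body is symmetric, so let $f=\rho_{\II K}^m$. It suffices to show that suitable multiples of $T^kf$ converge uniformly, at a geometric rate, to $1$ if $q<n$ and to some $\gamma1$ if $q=n$.

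\textbf{1. The case $q\le p$.} We quantify the maximum--minimum argument of \cite[Appendix B]{Lin}. Write $Tg=(T_1g)^d$, where $T_1g=\{A^*[(Ag)^{q-1}]\}^{1/(q-1)}$ and $d\le1$. If $1\le g\le R\le R_0$, the mean value theorem and \eqref{eq:kernel} give
\[
 1+c\Bigl(\int g-1\Bigr)\le T_1g\le R-c\Bigl(R-\int g\Bigr),
\]
with $c=c(R_0)\in(0,1)$. Thus $\max Tg/\min Tg-1\le(1-c)(R-1)$. Rescale to minimum $1$ after each step, and iterate.

\textbf{2. The case $q=n$.} The normalized orbit converges geometrically in $L^p$ to $\gamma1$, by Proposition~\ref{prop:gradient}. By Lemma~\ref{lem:bound} and \eqref{eq:lower}, it is uniformly bounded above and away from zero. Then \eqref{eq:lip} gives
\[
 \|f_{k+1}-\gamma1\|_\infty\le C\|f_k-\gamma1\|_n\le C\|f_k-\gamma1\|_p^{p/n}.
\]

\textbf{3. The case $p<q<n$.} Let $(f_k)$ be the normalized orbit, and suppose $f_k\to g$ weakly in $L^p$ along a subsequence. Then $Af_k\to Ag$ in $L^1$, and $Af_k$ is bounded in $L^n$. Hence $Af_k\to Ag$ in $L^q$, and $f_{k+1}\to Tg$ in $L^p$. By Lemma~\ref{lem:normal}, $g=Tg\ne0$, so $g=1$ by Theorem~\ref{thm:fixed}. Thus the whole orbit tends to $1$ in $L^p$, and uniformly as in case 2.

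For the rate we linearize, as in \cite[Section 8]{Lin}. The functions $h_k=f_k/\int f_k-1$ have mean zero and tend to zero uniformly. Taylor's formula gives $T(1+h)=1+d\,\NN h+O(\|h\|_\infty\NN|h|)$. Therefore
\[
 \|h_{k+1}\|_2\le(d\lambda_2+o(1))\|h_k\|_2,\qquad d\lambda_2=\frac{q-1}{n-1}<1 .
\]
By \eqref{eq:lip}, $\|T(1+h_k)-1\|_\infty\le C\|h_k\|_2^{2/n}$, which decays geometrically.
\end{proof}

Corollary~\ref{cor:periodic} follows because a convergent periodic sequence is constant. Conversely, balls are fixed up to dilation for every $q$, and centered ellipsoids are when $q=n$.

\begin{remark}[The range of indices]\label{rem:sharp}
Let $q>n$, and let $f=\gamma1$ be nonconstant on $\Sph$. Since $A$ is injective on even functions, $Af$ is nonconstant, and $\|Af\|_q>\|Af\|_n=\|f\|_p$. The ratio $\mathcal E$ of Lemma~\ref{lem:normal} is nondecreasing under $T$ for every $q>1$, and $\mathcal E(1)=1$. So the normalized orbit of a nonspherical centered ellipsoid never converges to the ball.

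For $q<n$, admissibility entered only through Theorem~\ref{thm:fixed}. In the remaining cases, Theorem~\ref{thm:main} is therefore equivalent to the statement that $1$ is the only smooth positive solution of $Tf=f$.
\end{remark}

\end{document}
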